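\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rqgr}{qgr-\!}
\newcommand{\kk}{{\Bbbk}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\KK}{{\mathbb K}}
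\newcommand{\DD}{{\mathbb D}}
\newcommand{\pt}{{\mathsf p}}
\newcommand{\mc}{\mathcal}
\newcommand{\too}{\longrightarrow}

\title{Minimal models of noncommutative surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Commutative projective surfaces are classified by means of the minimal model programme. We carry out this programme for smooth noncommutative projective surfaces whose numerical Grothendieck group has the usual shape. The surfaces are not assumed to contain a commutative curve, or even a point, and nothing is assumed about their birational type. We prove a Hodge index theorem and show that every $(-1)$-curve can be blown down to give another smooth projective surface. It follows that each surface contracts to one that has nef canonical class, is a conic bundle, or is anticanonically polarised.

We also show that the function skewfield of a conic bundle lies on Artin's conjectural list. For these surfaces, Artin's conjecture is thereby reduced to the other two kinds of minimal model.
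\end{abstract}

\maketitle

\section{Introduction}\label{INTRO}

We work over an algebraically closed field $\kk$ of characteristic zero. If $A$ is a noetherian connected graded (\emph{cg}) $\kk$-algebra, then $\rqgr A$ denotes the category of noetherian graded right $A$-modules modulo those of finite dimension. When $A$ is a domain of Gelfand-Kirillov dimension three, this category is a noncommutative projective surface, and its \emph{function skewfield} is $Q_{gr}(A)_0$.

The central problem of the subject is to classify these surfaces. Artin \cite{Ar} conjectured that every function skewfield lies on the following list:
\begin{enumerate}
\item[(i)] division rings that are finite dimensional over their centres;
\item[(ii)] quotient rings $\KK(z;\varphi,\delta)$ of Ore extensions of the function field $\KK$ of a curve;
\item[(iii)] function skewfields of Sklyanin algebras.
\end{enumerate}
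The commutative model for such a classification is well known.

\begin{theorem}[Castelnuovo, Enriques, Mori]\label{classical}
A $(-1)$-curve on a smooth projective surface can be contracted to give another smooth projective surface. After finitely many contractions one reaches a surface with nef canonical class, a ruled surface, or $\PP^2$.
\end{theorem}

Noncommutative versions of this theorem are known for surfaces that come with a good deal of commutative geometry. Chan and Ingalls \cite{CI} treat orders on commutative surfaces. Rogalski, Sierra and Stafford \cite{RSS1} contract line modules over elliptic algebras, which by definition contain an elliptic curve as a divisor, and they use this in \cite{RSS2,RSS3} to study birational maps and minimal models. Rains \cite{Ra} develops the birational geometry of the surfaces obtained from quantum planes and from Van den Bergh's $\PP^1$-bundles \cite{VdB3} by blowing up points as in \cite{VdB2}. In each case one knows in advance either how the surface was built or which commutative curve it contains. The closest result for surfaces given only by axioms is that of Chan and Nyman \cite{CN}. They start from a suitable rational curve of self-intersection zero, construct a morphism to a curve, and give conditions under which that morphism is a $\PP^1$-bundle.

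The aim of this paper is to prove an analogue of Theorem~\ref{classical} from homological and numerical assumptions alone. For a category $X$ we write $\chi(M,N)=\sum(-1)^i\dim\Ext^i_X(M,N)$, and $N(X)$ for the Grothendieck group modulo the radical of this form.

\begin{definition}\label{standard}
Let $A$ be a noetherian cg domain of Gelfand-Kirillov dimension three that is generated in degree one and satisfies the Artin-Zhang $\chi$-condition \cite{AZ}. We call $A$ \emph{standard} if $X=\rqgr A$ has the following properties.
\begin{enumerate}
\item[(a)] There is an autoequivalence $M\mapsto M\omega$ of $X$ giving Serre duality $\Ext^i(M,N)^*\cong\Ext^{2-i}(N,M\omega)$.
\item[(b)] The group $N(X)$ is finitely generated. A single line in $N(X)_\QQ$ contains the classes of all modules of Gelfand-Kirillov dimension one, and also the classes $[M[1]]-[M]$ and $[M\omega]-[M]$ for all Goldie torsion modules $M$.
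\end{enumerate}
\end{definition}

Condition (a) says that $X$ is smooth of dimension two. Condition (b) says that points are numerically proportional, and that twisting a curve changes it numerically only by points. It is a form of the surface-like condition of \cite{Ku,dTV}. Both hold for the coordinate ring of a smooth commutative surface, and for quantum planes.

Under these conditions the curves on $X$ span a rational vector space $\NS(X)$. It carries the intersection form $M\cdot N=-\chi(M,N)$ of Mori and Smith \cite{MS} and contains a canonical class $K$. Our first result is the Hodge index theorem.

\begin{theorem}[Theorem~\ref{thm:hodge}]\label{intro-1}
If $A$ is standard, then the intersection form on $\NS(\rqgr A)$ has signature $(1,\rho-1)$, where $\rho=\dim\NS(\rqgr A)$.
\end{theorem}

There is no reason for the shift functor to survive a contraction, so we work with a class of abelian categories. We call them \emph{smooth projective surfaces} (Definition~\ref{surface}), and the class contains $\rqgr A$ for every standard $A$. A \emph{$(-1)$-curve} is a critical one-dimensional object $E$ with $E^2<0$ and $K\cdot E<0$. Such an object automatically has $E^2=-1$.

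\begin{theorem}[Theorem~\ref{thm:blowdown}]\label{intro-2}
Let $E$ be a $(-1)$-curve on a smooth projective surface $X$. Then there is a smooth projective surface $X'$, with the same function skewfield as $X$, such that $D^b(X)=\langle E,D^b(X')\rangle$ and $\NS(X')=E^\perp$.
\end{theorem}

We can now state the main result.

\begin{theorem}[Theorems~\ref{thm:mmp}, \ref{thm:delpezzo} and \ref{thm:conic}]\label{intro-3}
Let $X$ be a smooth projective surface; for example, $X=\rqgr A$ with $A$ standard. After blowing down finitely many $(-1)$-curves, one obtains a smooth projective surface $Y$ for which one of the following holds.
\begin{enumerate}
\item The canonical class of $Y$ is nef.
\item $Y$ is a conic bundle. In this case the function skewfield of $X$ lies on Artin's list.
\item $Y$ is a del Pezzo surface. In this case $Y\simeq\rqgr B$ for a right noetherian cg domain $B$ of Gelfand-Kirillov dimension three, in such a way that $\omega$ is the shift $[-1]$.
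\end{enumerate}
\end{theorem}

The first alternative can be ruled out by looking at the Hilbert polynomial.

\begin{corollary}[Corollary~\ref{cor:negative}]\label{intro-4}
Let $A$ be standard, with $\dim A_n=an^2+bn+c$ for $n\gg0$, and suppose that $b>0$. Then either $Q_{gr}(A)_0$ lies on Artin's list, or $A$ is birational to an algebra $B$ as in Theorem~\ref{intro-3}(3).
\end{corollary}

Elliptic algebras have $\omega=[-1]$ (see \cite[Section~2]{RSS2}). The corollary therefore explains, without assuming anything about Sklyanin algebras, why rings of this shape are the ones to study.

We should say what is not proved here. We do not determine the function skewfields in cases (1) and (3), so we do not prove Artin's conjecture in full. We also do not show that the surface in case (3) has Picard number one. Our hypotheses exclude singular surfaces, which are allowed in \cite{RSS1}. They also exclude surfaces on which a numerically nontrivial curve has been collapsed to a module of Gelfand-Kirillov dimension one.

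Several of the methods are borrowed. The contraction uses a tilt of $X$ modelled on Bridgeland's perverse sheaves \cite{Br}. The rationality of the nef threshold is proved by the Diophantine argument familiar from \cite{Ka}, and the ampleness in case (3) by an argument in the style of Reider \cite{Re}. For conic bundles we construct a generic fibre and analyse its almost split sequence, following the pattern of the tame bimodules of Dlab and Ringel \cite{DR}. The infinite dihedral group that then appears is also the basis of Rains's description of ruled surfaces in \cite[Section~2]{Ra}.

The contents are as follows. Section~\ref{BACKGROUND} gives the axioms and their first consequences, and Section~\ref{HODGE} proves Theorem~\ref{intro-1}. Blowing down is treated in Section~\ref{BLOWDOWN}. In Section~\ref{MINIMAL} we run the minimal model programme and describe the del Pezzo case. Section~\ref{FIBRES} constructs the generic fibre of a conic bundle, and Section~\ref{CONIC} uses it to compute the function skewfield.

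\section{Basic concepts}\label{BACKGROUND}

In this section we define the surfaces to be studied and collect the formul\ae\ that will be used throughout. We write $\hom$ and $\ext^i$ for the dimensions of $\Hom$ and $\Ext^i$.

Let $X$ be a $\kk$-linear noetherian abelian category with finite dimensional $\Ext$ groups. The first three axioms are these.
\begin{enumerate}
\item[(S1)] There is an autoequivalence $\omega$ of $X$ such that $M\mapsto M\omega[2]$ is a Serre functor of $D^b(X)$.
\item[(S2)] There is an additive function $\rk$ from objects to non-negative integers, and an ample sequence $O_1,O_2,\dots$ of torsionfree objects of rank one.
\item[(S3)] The group $N(X)$ is finitely generated, and $\chi$ is symmetric on classes of rank zero. There is a class $\pt\in N(X)_\QQ$ of rank zero with $\chi(M,\pt)=\chi(\pt,M)=\rk M$ for all $M$.
\end{enumerate}
Here an object is \emph{torsion} if it has rank zero, and \emph{torsionfree} if it has no nonzero torsion subobject. The sequence is \emph{ample} if two conditions hold for every $M$. First, $\Ext^i(O_n,M)=0$ for $i>0$ and $n\gg0$. Second, for each $n_0$, $M$ is a quotient of a finite sum of $O_n$ with $n\geq n_0$.

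Let $\NS(X)$ be the space of rank zero classes in $N(X)_\QQ$, modulo $\QQ\pt$. The form $x\cdot y=-\chi(x,y)$ on $\NS(X)$ is symmetric and nondegenerate. If $L,L'$ have rank one, then $L'-L$ denotes the class of $[L']-[L]$ in $\NS(X)$.

By Serre duality $\omega$ preserves rank. If $x$ and $y$ have rank zero, then $\chi(y,x\omega-x)=\chi(x,y)-\chi(y,x)=0$, so $x\omega-x\in\QQ\pt$. Thus the \emph{canonical class} $K=L\omega-L$ does not depend on $L$. For $M$ torsion and $L,L'$ of rank one, bilinearity and Serre duality give
\begin{gather}
[M\omega]=[M]+(K\cdot M)\pt,\qquad \chi(M,L)=\chi(L,M)+K\cdot M,\label{eq:twist}\\
2\chi(L,L')=\chi(L,L)+\chi(L',L')+\Delta\cdot(\Delta-K)\qquad\text{for }\Delta=L'-L.\label{eq:RR}
\end{gather}
If $0\to L'\to L\to M\to0$ is exact, they also give
\begin{equation}\label{eq:elem}
\chi(L,L)-\chi(L',L')\ =\ 2\chi(L,M)+K\cdot M+M^2\ =\ 2\chi(L',M)+K\cdot M-M^2 .
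\end{equation}

The remaining two axioms concern a \emph{polarisation} $h\in\NS(X)$.
\begin{enumerate}
\item[(S4)] We have $h^2>0$. Every nonzero torsion object $M$ satisfies either $h\cdot M>0$, or $[M]=c\pt$ with $c>0$. There are torsionfree objects $H_n$ of rank one, for $n\in\ZZ$, such that $H_n-H_0=nh$ and $\chi(H_n,H_n)$ is bounded below.
\item[(S5)] The intersection form is negative definite on $h^\perp$.
\end{enumerate}

\begin{definition}\label{surface}
A \emph{smooth projective surface} is a category $X$ satisfying (S1)--(S5).
\end{definition}

\emph{In the rest of this section only (S1)--(S4) are assumed.}

\begin{notation}\label{curves}
A torsion object $M$ is \emph{finite} if $h\cdot M=0$, and \emph{pure} if it has no nonzero finite subobject. A \emph{curve} is a nonzero pure object all of whose proper quotients are finite. The numbers $h\cdot M$ form a discrete set, so every torsion object has a filtration whose factors are curves or finite objects. A nonzero map between curves is injective with finite cokernel. A class $R$ is \emph{nef} if $R\cdot M\geq0$ for all torsion $M$.

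A nonzero map between torsionfree objects of rank one is injective. By (S2), all such objects have the same injective hull $\DD$ in the Grothendieck category $\Ind X$. The division ring $D=\End(\DD)$ is the \emph{function skewfield} of $X$. For $X=\rqgr A$ it is $Q_{gr}(A)_0$.
\end{notation}

Let $L,L'$ be torsionfree of rank one. If $\Hom(L,L')\neq0$ then $h\cdot(L'-L)\geq0$. By Serre duality it follows that
\begin{equation}\label{eq:ext2}
\Ext^2(L,L')=0\qquad\text{whenever}\quad h\cdot(L'-L)>h\cdot K.
\end{equation}

\begin{lemma}\label{lem:bounds}
Let $L$ be torsionfree of rank one.
\begin{enumerate}
\item Every ascending chain of torsionfree objects $L\subseteq L_1\subseteq L_2\subseteq\cdots$ with each $L_i/L$ finite is eventually constant.
\item The number $\chi(L,M)$ is bounded below as $M$ runs over the torsion quotients of $L$ with a given class in $\NS(X)$.
\end{enumerate}
\end{lemma}

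\begin{proof}
(1) Write $[L_i]=[L]+c_i\pt$. By \eqref{eq:ext2} we can choose $H=H_m$ with $\Ext^2(L_i,H)=0$ for all $i$. Then $\chi(L,H)+c_i=\chi(L_i,H)\leq\hom(L_i,H)\leq\hom(L,H)$. So the integers $c_i$ are bounded.

(2) Let $L'$ be the kernel of $L\to M$. For $H=H_m$ with $m\ll0$, depending only on the given class, we have $\Ext^2(H,L')=0$. Hence $\chi(H,L)-\chi(H,M)\leq\hom(H,L')\leq\hom(H,L)$. Finally, $\chi(H,M)-\chi(L,M)$ depends only on the given class.
\end{proof}

\section{The Hodge index theorem}\label{HODGE}

In this section $A$ is a standard algebra, $X=\rqgr A$, and $O$ is the image of $A$ in $X$. We show that $X$ is a smooth projective surface. The only serious point is (S5).

\begin{lemma}\label{lem:graded}
The category $X$ satisfies (S1)--(S4), with $h=O[1]-O$. For torsion $M$ one has $[M[1]]=[M]+(h\cdot M)\pt$.
\end{lemma}

\begin{proof}
(S1) is assumed. For (S2), take Goldie rank and $O_n=O[-n]$, which is ample by \cite[Theorem~7.4]{AZ}.

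Let $\sigma$ be the shift, acting on $N(X)$. Put $u=(\sigma-1)[O]$ and $v=(\sigma-1)u$. Every class of rank zero is a difference of classes of torsion objects. So $v$ lies on the line in Definition~\ref{standard}(b), and $\sigma v=\pm v$. Since $\dim A_n=\chi(O,\sigma^nO)$ for $n\gg0$ and $A$ has Gelfand-Kirillov dimension three, we must have $\sigma v=v$ and $d=\chi(O,v)>0$.

It follows that $\chi(v,u)=\chi((\sigma^{-1}-1)v,O)=0$. For torsion $M$ we deduce that
\[\chi(M,v)=\chi((\sigma^{-1}-1)M,u)\in\QQ\,\chi(v,u)=0.\]
Symmetrically, $\chi(v,M)=0$. Also $\chi(v,O)=\chi(O,\sigma^{-2}v)=d$. Hence $\pt=v/d$ is as in (S3). For $x,y$ of rank zero, $\chi(x,y)=\chi(y,x\omega)=\chi(y,x)$, because $x\omega-x\in\QQ\pt$.

Finally, $h^2=d$, and for torsion $M$ we have $h\cdot M=\chi(O,M)-\chi(O,M[-1])$. This is the coefficient of $n$ in the Hilbert polynomial of $M$. It gives the last assertion of the lemma, and also (S4) with $H_n=O[n]$.
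\end{proof}

The usual proof of the Hodge index theorem applies Riemann-Roch to powers of a line bundle. We have no tensor products, but the next lemma is an adequate substitute.

\begin{lemma}\label{lem:powers}
Let $\Delta\in\NS(X)$ be the class of an element of $N(X)$. There are torsionfree objects $L_l$ of rank one, for $l\geq1$, and a constant $c$ such that $L_l-O=l\Delta$ and $\chi(L_l,L_l)\geq-cl$.
\end{lemma}

\begin{proof}
Let $C$ be a curve. The kernel of a nonzero map $O[-n]\to C$ contains a copy of some $O[-n-m]$, so $mh-C$ is a sum of classes of curves. We may therefore write $\Delta=nh-C_1-\dots-C_r$ for some $n\in\ZZ$ and curves $C_i$.

Now let $L$ be torsionfree of rank one and let $C$ be one of the $C_i$. By Lemma~\ref{lem:graded} there is a shift $C[j]$ with $1\leq\chi(L,C[j])\leq h\cdot C$. Since $\Ext^2(L,C[j])=\Hom(C[j],L\omega)^*=0$, there is a nonzero map $L\to C[j]$. Its image $M$ has the same class as $C$ in $\NS(X)$, and $\chi(L,M)\leq h\cdot C$. By \eqref{eq:elem} its kernel $L'$ satisfies
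\[L'-L=-C,\qquad \chi(L',L')\ \geq\ \chi(L,L)-2h\cdot C-K\cdot C-C^2.\]
The loss here does not depend on $L$. To obtain $L_l$, start from $O[ln]$ and apply this construction $l$ times for each $C_i$.
\end{proof}

\begin{theorem}\label{thm:hodge}
If $A$ is standard, then $X=\rqgr A$ satisfies (S5). Thus $X$ is a smooth projective surface.
\end{theorem}

\begin{proof}
The form is nondegenerate on $h^\perp$. So if (S5) fails, there is a class $\Delta$ with $\Delta\cdot h=0$ and $\Delta^2>0$. After scaling, we may assume that $\Delta$ comes from $N(X)$ and that $\Delta^2>3d$, where $d=h^2$.

Apply Lemma~\ref{lem:powers} to $\Delta-h$. Then $L_l-O[-2l]=l(h+\Delta)$ and $O-L_l=l(h-\Delta)$. By \eqref{eq:RR} and \eqref{eq:ext2}, for large $l$ both $\hom(O[-2l],L_l)$ and $\hom(L_l,O)$ are at least
\[\tfrac12(d+\Delta^2)\,l^2-c'l\]
for a constant $c'$. In particular $L_l$ embeds in $O$. Hence $\hom(O[-2l],L_l)\leq\dim A_{2l}$, which is $2dl^2$ up to a term linear in $l$. This contradicts $\Delta^2>3d$.
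\end{proof}

\section{Blowing down}\label{BLOWDOWN}

From now on $X$ is a smooth projective surface. In this section we fix a \emph{$(-1)$-curve} $E$; that is, a curve with $E^2<0$ and $K\cdot E<0$. Set $\kappa=-K\cdot E$, so that $[E\omega^j]=[E]-j\kappa\pt$. We call the curves $E\omega^j$, for $j\in\ZZ$, the \emph{twists} of $E$.

\begin{lemma}\label{lem:E}
\begin{enumerate}
\item $\RHom(E,E)=\kk$, and so $E^2=-1$.
\item A curve with the same class as $E$ in $\NS(X)$ is a twist of $E$. Up to isomorphism, the nonzero subobjects of $E$ are the $E\omega^j$ with $j\geq0$.
\item If $C$ is a curve that is not a twist of $E$, then $E\cdot C\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If there is a nonzero map of curves $C\to C'$, then $[C']-[C]=c\pt$ with $c\geq0$. We use this repeatedly.

(1) We get $\Ext^2(E,E)=\Hom(E,E\omega)^*=0$. Also $\End(E)=\kk$ and $\chi(E,E)>0$, which proves (1).

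(2) Let $[C]=[E]+c\pt$, and choose $j$ with $-(j+1)\kappa<c\leq-j\kappa$. Then $\chi(C,E\omega^j)=\chi(E\omega^j,C)=1$. The corresponding $\Ext^2$ groups are dual to $\Hom(E\omega^j,C\omega)$ and $\Hom(C,E\omega^{j+1})$, which vanish. So there are nonzero maps in both directions, and $C\cong E\omega^j$. For $j\geq0$ we likewise have $\chi(E\omega^j,E)=1$ and $\Ext^2(E\omega^j,E)=0$, so $E\omega^j$ embeds in $E$.

(3) By (2), both $\Hom(E,C)$ and $\Ext^2(E,C)=\Hom(C,E\omega)^*$ are zero.
\end{proof}

Let $\mc T=\{M\in X:\Hom(M,E)=0\}$. Let $\mc F$ consist of the objects that have a finite filtration with factors $E\omega^j$, $j\geq0$. Note that
\begin{equation}\label{eq:F}
\Ext^2(Q,E)=0\quad\text{and}\quad \Ext^2(Q,T)=\Hom(T,Q\omega)^*=0\qquad\text{for }Q\in\mc F,\ T\in\mc T.
\end{equation}

\begin{lemma}\label{lem:torsionpair}
$(\mc T,\mc F)$ is a torsion pair in $X$.
\end{lemma}

\begin{proof}
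Clearly $\Hom(\mc T,\mc F)=0$. Suppose that $M\to E$ is nonzero, with kernel $M'$ and image $Q\cong E\omega^j$. Then
\[\hom(M',E)\ \leq\ \hom(M,E)-\hom(Q,E)+\ext^1(Q,E)\ =\ \hom(M,E)-1.\]
Repeating this finitely often gives a subobject $tM\in\mc T$ with $M/tM\in\mc F$.
\end{proof}

Let $\mc P\subset D^b(X)$ be the tilted heart \cite{HRS}. It consists of the complexes $N$ with $H^{-1}(N)\in\mc F$, $H^0(N)\in\mc T$ and no other cohomology. Put
\[\mc D'=\{N\in D^b(X):\RHom(N,E)=0\},\qquad X'=\mc P\cap\mc D'.\]
As $E$ is exceptional, $D^b(X)=\langle E,\mc D'\rangle$. The inclusion of $\mc D'$ has a right adjoint $\pr$, defined by the triangle $\pr N\to N\to\RHom(N,E)^*\otimes E$. The category $\mc D'$ has a Serre functor, given by $N\mapsto\pr(N\omega)[2]$; see \cite{BK}.

\begin{lemma}\label{lem:heart}
\begin{enumerate}
\item The $t$-structure with heart $\mc P$ restricts to a bounded $t$-structure on $\mc D'$, with heart $X'$.
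\item $\pr(\mc P)\subseteq X'$.
\item $N\mapsto N\omega'=\pr(N\omega)$ is an autoequivalence of $X'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $S=E[1]\in\mc P$. For $N\in\mc P$, \eqref{eq:F} shows that $\Hom(N,S[i])=0$ unless $i\in\{0,1\}$.

(1) The spectral sequence computing $\RHom(N,S)$ from the $\mc P$-cohomology of a complex $N$ has only two adjacent columns, so it degenerates. Hence if $N\in\mc D'$, then its $\mc P$-cohomology objects lie in $\mc D'$.

(2) For $N\in\mc P$ there is a triangle $\pr N\to N\to S^a\oplus S^b[1]$. So $\pr N$ has $\mc P$-cohomology only in degrees $0$ and $1$, and the part in degree $1$ is a quotient of $S^a$. That part is therefore $Q[1]$ for some $Q\in\mc F$. It lies in $\mc D'$ by (1), so $\Hom(Q,E)=0$ and $Q=0$.

(3) Let $N\in X'$ and $T=H^0(N)$. Since $\mc F\omega\subseteq\mc F$, the complex $N\omega$ is an extension of $Q=T\omega/t(T\omega)$ by an object of $\mc P$. We have $Q\in\mc F$ and $\Hom(Q,E\omega)=0$. So the top factor in a filtration of $Q$ is $E$. As $\Ext^1(E,E\omega)=\Ext^1(E,E)^*=0$, the kernel of $Q\to E$ again has no nonzero map to $E\omega$. By induction $Q$ is a direct sum of copies of $E$. Thus $\pr Q=0$, and $N\omega'\in X'$ by (2). Finally, an autoequivalence of $\mc D'$ that maps the heart of a bounded $t$-structure into itself restricts to an autoequivalence of that heart.
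\end{proof}

Say that a complex $N$ is \emph{supported on $E$} if its cohomology objects are filtered by finite objects and twists of $E$. In that case we write $[N]=r[E]+\ell(N)\pt$. Here $r=\chi(N,E)$, so $r=0$ when $N\in\mc D'$. For $Q\in\mc F$ we have $\ell(Q[1])\geq0$.

\begin{lemma}\label{lem:noeth}
\begin{enumerate}
\item If $0\neq N\in X'$ is supported on $E$, then $\ell(N)>0$.
\item The category $X'$ is noetherian.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As in the proof of Lemma~\ref{lem:heart}(2), $T=H^0(N)$ is nonzero. So it suffices to show that $\ell(T)>0$ for every nonzero $T\in\mc T$ supported on $E$. This is clear if $T$ is finite. Otherwise $\chi(T,E)>0$ while $\Hom(T,E)=0$. Hence $\Ext^2(T,E)\neq0$, and there is a nonzero map $E\omega^{-1}\to T$. Its image is finite or isomorphic to $E\omega^{-1}$, so has $\ell>0$. Its cokernel lies in $\mc T$, and we conclude by noetherian induction.

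(2) Let $N\to N_1\to N_2\to\cdots$ be epimorphisms in $X'$. They induce epimorphisms on $H^0$, which we may assume to be isomorphisms. If $Z_i=\ker(N\to N_i)$, then
\[0\too H^{-1}(Z_i)\too H^{-1}(N)\too H^{-1}(N_i)\too H^0(Z_i)\too0\]
is exact. Thus $Z_i$ is supported on $E$ and $\ell(Z_i)\leq\ell(H^{-1}(N)[1])$. The values of $\ell$ are discrete, so by (1) the chain $Z_i$ is eventually constant.
\end{proof}

\begin{lemma}\label{lem:ample}
For $n\gg0$, the objects $O'_n=tO_n$ lie in $X'$. They form an ample sequence there, and $D^b(X')\simeq\mc D'$.
\end{lemma}

\begin{proof}
Put $Q_n=O_n/O'_n\in\mc F$. By \eqref{eq:F} and the ampleness of $O_n$, for $n\gg0$ we have $\Ext^i(O'_n,E)=0$ for $i>0$. So $O'_n\in X'$.

Let $N\in X'$ and $T=H^0(N)$. The same reasoning gives $\Ext^i(O'_n,T)=0$ for $i>0$ and $\Ext^2(O'_n,H^{-1}(N))=0$, provided $n\gg0$. Hence $\Hom(O'_n,N[i])=0$ for $i>0$, and $\Hom(O'_n,N)\to\Hom(O'_n,T)$ is onto.

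Suppose that $\Hom(O'_n,N)=0$ for all large $n$. Then every map $O_n\to T$ with $n$ large factors through $Q_n$. So $T$ is a quotient of an object of $\mc F$, and $N$ is supported on $E$. Now $\ell(N)=\chi(O'_n,N)=0$, whence $N=0$ by Lemma~\ref{lem:noeth}(1).

For general $N$, let $N_0$ be the sum of the images of all maps $O'_n\to N$ with $n\geq n_0$. This exists because $X'$ is noetherian. For large $n$ we have $\Hom(O'_n,N_0[1])=0$, and hence $\Hom(O'_n,N/N_0)=0$. So $N_0=N$.

In particular, for $N,N'\in X'$ and $i>0$, every morphism $N\to N'[i]$ is killed by some epimorphism onto $N$. By \cite[3.1.16]{BBD}, the realisation functor $D^b(X')\to\mc D'$ is an equivalence.
\end{proof}

\begin{theorem}\label{thm:blowdown}
The category $X'$ is a smooth projective surface with the same function skewfield as $X$, and $D^b(X)=\langle E,D^b(X')\rangle$. One has $\NS(X')=E^\perp$, with polarisation and canonical class
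\[h'=h+(h\cdot E)E,\qquad K'=K+(K\cdot E)E.\]
\end{theorem}

\begin{proof}
(S1) and the decomposition follow from the preceding lemmas. We restrict the rank function from $X$. A torsion object of $\mc P$ has no nonzero map to a torsionfree object of $X$. So the $O'_n$ are torsionfree in $X'$, which gives (S2).

We have $N(X')=\{x\in N(X):\chi(x,E)=0\}$, and this contains a multiple of $\pt$. The functor $\pr$ induces the orthogonal projection $\NS(X)\to E^\perp$. This gives (S3), (S5), the formula for $K'$, and $h'^2>0$.

By Lemma~\ref{lem:E}(3), $h'\cdot C>0$ for every curve $C$ on $X$ other than the twists of $E$, and $h'\cdot E=0$. So a nonzero torsion object $N\in X'$ either has $h'\cdot N>0$, or is supported on $E$. In the latter case $[N]=\ell(N)\pt$ with $\ell(N)>0$.

To complete (S4) we must construct the objects $H'_n$. Choose $j=j(n)$ so that $M=H_n\omega^j$ has $|\chi(M,E)|\leq\kappa$. Then $\chi(E,M)$ is also bounded, by \eqref{eq:twist}. Hence
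\[\chi(\pr M,\pr M)=\chi(M,M)-\chi(M,E)\chi(E,M)\]
is bounded below. The object $M'=\pr(tM)$ lies in $X'$, and it is torsionfree there because $\pr$ is a right adjoint. Its class is $[\pr M]+\ell\pt$, where $\ell=\ell((M/tM)[1])\geq0$. So $\chi(M',M')\geq\chi(\pr M,\pr M)$, and we may take $H'_n=M'(\omega')^{-j}$.

Finally, in both $X$ and $X'$ every torsionfree object of rank one receives a nonzero map from some $O'_n$. So both function skewfields consist of the fractions $ab^{-1}$ with $0\neq b\in\Hom(O'_n,O'_m)$ and $a\in\Hom(O'_n,O'_m)$. These Hom spaces are the same in the two categories.
\end{proof}

We say that $X'$ is obtained from $X$ by \emph{blowing down} $E$.

\section{Minimal models}\label{MINIMAL}

We now study what remains when there is nothing left to blow down. By (S5), the classes $x\in\NS(X)_{\mathbb R}$ with $x^2\geq0$ and $h\cdot x\geq0$ form a closed convex cone, the \emph{positive cone}. Any two of its elements have non-negative product.

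\begin{definition}\label{conic-defn}
The surface $X$ is \emph{del Pezzo} if $-K$ is a positive multiple of $h$. It is a \emph{conic bundle} if there is a nonzero nef class $R\in\NS(X)$ such that:
\begin{enumerate}
\item[(a)] $R^2=0$ and $K\cdot R<0$;
\item[(b)] every torsion object $M$ with $R\cdot M=0$ has class in $\QQ_{\geq0}R$;
\item[(c)] there are torsionfree objects $L,L'$ of rank one with $L'-L\in\QQ R$ and $\hom(L,L')\geq2$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:mmp}
After finitely many blowdowns, any smooth projective surface becomes one that has no $(-1)$-curves. A surface with no $(-1)$-curves has nef canonical class, is a conic bundle, or is del Pezzo.
\end{theorem}

\begin{proof}
Each blowdown lowers $\dim\NS$ by one, which proves the first assertion.

Suppose that $X$ has no $(-1)$-curves and that $K$ is not nef. Every curve $C$ with $K\cdot C<0$ has $C^2\geq0$, and so lies in the positive cone. There is at least one such curve. So $h+tK$ lies outside the positive cone for large $t$. Let $t_0>0$ be the least value at which it meets the boundary, and put $R=h+t_0K$. Then $R^2=0$. If $R=0$, then $X$ is del Pezzo, so assume that $R\neq0$. Then $h\cdot R>0$, and from $0=R^2=h\cdot R+t_0K\cdot R$ we get $K\cdot R<0$.

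Let $C$ be a curve. If $K\cdot C\geq0$, then $R\cdot C>0$. Otherwise $C$ lies in the positive cone, so $R\cdot C\geq0$, with equality only if $C$ is proportional to $R$. Hence $R$ is nef and satisfies (b).

It remains to prove that $t_0$ is rational and that (c) holds. Consider pairs of integers $a>0$ and $b$ with $\epsilon=b-at_0\in[0,1/a)$. Put
\[\Delta=H_a\omega^b-H_0=ah+bK=aR+\epsilon K.\]
Then $\Delta^2$ is bounded, while $-K\cdot\Delta$ and $h\cdot\Delta$ tend to infinity with $a$. By \eqref{eq:RR}, \eqref{eq:ext2} and (S4), so does $\hom(H_0,H_a\omega^b)$.

If $t_0$ is irrational, then there are such pairs with $a$ arbitrarily large and $\epsilon>0$. The cokernel of a nonzero map $H_0\to H_a\omega^b$ is then a torsion object of class $\Delta$. But $R\cdot\Delta=\epsilon K\cdot R<0$, which contradicts the fact that $R$ is nef. So $t_0$ is rational, and a pair with $\epsilon=0$ and $a$ large gives (c).
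\end{proof}

We next show that in the del Pezzo case one returns to the world of graded rings.

\begin{theorem}\label{thm:delpezzo}
Let $X$ be del Pezzo with no $(-1)$-curves. Then there is a torsionfree object $L$ of rank one such that $B=\bigoplus_{n\geq0}\Hom(L,L\omega^{-n})$ is a right noetherian cg domain, with
\[\dim B_n=\tfrac12K^2n(n+1)+\chi(L,L)\qquad\text{for }n\gg0.\]
There is an equivalence $X\simeq\rqgr B$ under which $\omega$ becomes $[-1]$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:bounds}(1) we can choose $L\subset\DD$ such that $\DD/L$ has no nonzero finite subobject. Each $L\omega^n$ has the same property. By \eqref{eq:ext2}, every torsionfree object $M$ of rank one satisfies $\chi(M,M)\leq1$. All curves lie in the positive cone.

We first claim that $\Ext^1(L\omega^n,M)=0$ for such an $M$ and all $n\gg0$. Choose $i$ with $\Ext^1(O_i,M)=0$ and with $e=K\cdot(O_i-L)$ large. This is possible because each $H_m$ receives nonzero maps from infinitely many $O_i$. For $n\gg0$, \eqref{eq:RR} and \eqref{eq:ext2} give an embedding $L\omega^n\to O_i$. Its cokernel $G$ is pure, and $-K\cdot G=nK^2-e$. It suffices to show that $\Ext^2(G,M)=\Hom(M,G\omega)^*$ vanishes.

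Suppose that $C$ is the image of a nonzero map $M\to G\omega$, and put $k=-K\cdot C>0$. Let $M'$ be the kernel of this map, and let $L'\subseteq O_i$ be the preimage of $C\omega^{-1}$. By \eqref{eq:twist} and \eqref{eq:elem},
\begin{align*}
\chi(M',M')&=\chi(M,M)-2\chi(M,C)+k-C^2,\\
\chi(L',L')&=\chi(L,L)+2\chi(L,C)+2(n+1)k-k-C^2.
\end{align*}
Both left-hand sides are at most $1$. Moreover $\chi(L,C)-\chi(M,C)=(M-L)\cdot C$, which is bounded in absolute value by a fixed multiple of $k$ since $C$ lies in the positive cone. Adding the two equations gives $C^2\geq(n-c)k$, where $c$ depends only on $L$ and $M$. On the other hand, $C^2\leq k^2/K^2$ by (S5). Therefore
\[(n-c)K^2\ \leq\ k\ \leq\ -K\cdot G\ =\ nK^2-e.\]
This is false once $e>cK^2$, and the claim follows.

Now let $N\in X$ be arbitrary. It is a quotient of a finite sum of $O_i$, so $\Ext^2(L\omega^n,N)=\Hom(N,L\omega^{n+1})^*=0$ for $n\gg0$. Applying this to the kernel of such a surjection, and using the claim, we get $\Ext^1(L\omega^n,N)=0$ for $n\gg0$. If $N\neq0$ then $\chi(L\omega^n,N)>0$ for large $n$, so $\Hom(L\omega^n,N)\neq0$. As in the proof of Lemma~\ref{lem:ample}, the $L\omega^n$ therefore form an ample sequence. The theorem now follows from \cite[Theorem~4.5]{AZ} and \eqref{eq:RR}.
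\end{proof}

\section{Generic fibres}\label{FIBRES}

In the last two sections $X$ is a conic bundle with class $R$. We must find a commutative field of transcendence degree one inside $D$, although no base curve is given and no moduli spaces are available. The field will appear as the endomorphism ring of a generic fibre, which is an object of $\Ind X$.

We will use two standard facts. A division ring that is finite dimensional, on one side, over a commutative subfield is finite dimensional over its centre. If that subfield is the function field of a curve, then the division ring is commutative, by Tsen's theorem. \emph{We assume from now on that $D$ is not finite dimensional over its centre.}

For the function field $\KK$ of a curve, let $X_\KK$ be the category of objects of $\Ind X$ with a $\KK$-action that are generated over $\KK$ by an object of $X$. It is noetherian, by the Hilbert basis theorem \cite[Section~B5]{AZ2}. Morphisms and Ext groups without a subscript are taken in $\Ind X$ and ignore the $\KK$-action.

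\begin{lemma}\label{lem:pencil}
Let $\KK_0=\kk(x)$, and let $0\neq N\in X_{\KK_0}$ be generated by a subobject $M_0\in X$. There are subobjects $M\subset M'$ of $N$, lying in $X$, with the following properties.
\begin{enumerate}
\item There is an exact sequence $0\to\KK_0\otimes M\to\KK_0\otimes M'\to N\to0$.
\item $M'/M$ is a nonzero quotient of $M_0$.
\item $N/M$ is a union of objects of $X$ that are filtered by objects of class $[M']-[M]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $M_n=\sum_{i\leq n}x^iM_0$. Multiplication by $x$ gives surjections $M_n/M_{n-1}\to M_{n+1}/M_n$ between quotients of $M_0$, so these are isomorphisms for large $n$. For such an $n$ take $M=M_n$ and $M'=M_{n+1}$. If $M=M'$, then $x$ would be an algebraic endomorphism of $M$, which is impossible. This proves (2).

Comparing associated graded objects shows that
\[0\too\kk[x]\otimes M\xrightarrow{\ x\otimes1-1\otimes x\ }\kk[x]\otimes M'\too\kk[x]M_0\too0\]
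is exact, and (1) follows by localising. Finally, $\kk[x]M_0/M$ is filtered by copies of $M'/M$, while $N/\kk[x]M_0$ is filtered by the objects $M'/(x-\mu)M$ for $\mu\in\kk$.
\end{proof}

For $N\in X_\KK$, we apply the lemma to a subfield $\KK_0=\kk(x)$ of $\KK$. It has the following consequences, for $G\in X$.
\begin{itemize}
\item The spaces $\Ext^i(G,N)$ are finite dimensional over $\KK$. Their Euler characteristic is $\chi(G,[N])$, where $[N]=[N]_\KK$ is the class $[M'/M]/[\KK:\KK_0]$. We write it as $\chi(G,N)$. The class $[N]$ is additive in $N$.
\item Over $\KK_0$, the spaces $\Ext^i_{\KK_0}(N,\KK_0\otimes G)$ and $\Ext^{2-i}(G,N\omega)$ are dual.
\item If $\Hom(M'/M,G)=0$, then $\Hom_{\KK_0}(N,\KK_0\otimes G)=0$. This is because a pencil of linear maps with one injective member is generically injective.
\end{itemize}
We call $N$ \emph{finite} if $[N]=c\pt$. A subobject with such a quotient has \emph{colength} $c$. An object of $X$ or $X_\KK$ is \emph{vertical} if its class has rank zero and is orthogonal to $R$. Since $R$ is nef, subquotients of vertical objects are vertical. By Definition~\ref{conic-defn}, the Euler form vanishes on pairs of vertical classes.

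\begin{definition}\label{fibre-defn}
A \emph{generic fibre} is a nonzero vertical object $F\in X_{\KK_0}$ that embeds in $\DD$ as an object of $\Ind X$, and all of whose proper quotients in $X_{\KK_0}$ are finite.
\end{definition}

\begin{lemma}\label{lem:exist}
Generic fibres exist, and none of them is finite.
\end{lemma}

\begin{proof}
Let $s_0,s_1:L\to L'\subset\DD$ be independent maps as in Definition~\ref{conic-defn}(c). Then $x=s_1s_0^{-1}\in D$ is transcendental over $\kk$. The subobject $\kk(x)L'$ of $\DD$ is a quotient of the cokernel of $x\otimes s_0-1\otimes s_1:\KK_0\otimes L\to\KK_0\otimes L'$, so it is vertical. Any nonzero $\KK_0$-subobject $F$ of it with $h\cdot[F]$ minimal is a generic fibre.

Suppose that $[F]=c\pt$. Given finitely many elements of $D$, there is an embedding $O_n\subset\DD$, with $n$ as large as we like, which they all map into $F$. Since $\dim_{\KK_0}\Hom(O_n,F)=c$ for $n\gg0$, we get $\dim_{\KK_0}D\leq c$. This has been excluded.
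\end{proof}

If $F$ is a generic fibre then so is each $F\omega^j$. So is any $\KK_0$-stable subobject of $\DD$ that is \emph{commensurable} with $F$, meaning that its intersection with $F$ has finite colength in both.

\begin{lemma}\label{lem:orth}
Let $F$ be a generic fibre.
\begin{enumerate}
\item There is a subobject $L\in X$ of $F$ such that $F/L$ is a union of pure vertical objects.
\item If $G\in X$ is torsion, then $\Ext^i(G,F)=0$ for $i\neq1$. In particular, $\RHom(G,F)=0$ if $G$ is vertical.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $M$ as in Lemma~\ref{lem:pencil}(3), and enlarge it inside $F$ using Lemma~\ref{lem:bounds}(1).

(2) Certainly $\Hom(G,F)=0$. By duality we must show that $\Hom_{\KK_0}(F,\KK_0\otimes G)=0$ for all torsion $G$. Such a map cannot be injective, since $F\subset\DD$. So its image is finite, and is therefore zero if $G$ is pure. Thus $\RHom(G,F)=0$ for every pure vertical $G$ and every generic fibre $F$.

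It remains to exclude a nonzero map $f:F\to\KK_0\otimes P$, where $P\in X$ is simple and finite. Such a map is onto, and its kernel is a generic fibre. By the previous paragraph, $\Hom(G,P)=0$ for all pure vertical $G$. But $F/L$ maps onto $(\KK_0\otimes P)/f(L)$, which is a nonzero direct sum of copies of $P$. This contradicts (1).
\end{proof}

\begin{notation}
For generic fibres $F$ and $F'$, we write $L\subset F$ and $L'\subset F'$ for subobjects as in Lemma~\ref{lem:orth}(1). By that lemma,
\begin{equation}\label{eq:restrict}
\Ext^i(F',F)=\Ext^i(L',F).
\end{equation}
These groups vanish for $i\geq2$, since $\Hom_{\KK_0}(F,\KK_0\otimes L'\omega)=0$. They have a \emph{left} action of $\KK_0$ through $F$ and a \emph{right} action through $F'$.
\end{notation}

The next result says that generic fibres satisfy the Serre duality of a curve.

\begin{lemma}\label{lem:duality}
Let $F,F'$ be generic fibres and let $i\in\{0,1\}$. The right dimension of $\Ext^i(F',F)$ equals the left dimension of $\Ext^{1-i}(F,F'\omega)$.
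\end{lemma}

\begin{proof}
By \eqref{eq:restrict}, $\Ext^{1-i}(F,F'\omega)$ is dual to $\Ext^{1+i}_{\KK_0}(F',\KK_0\otimes L)$. For vertical $G\in X$, the complex $\RHom_{\KK_0}(F',\KK_0\otimes G)$ is dual to a shift of $\RHom(G,F'\omega)=0$. So we may replace $L$ by $F$.

Now use the resolution $0\to\KK_0\otimes F'\to\KK_0\otimes F'\to F'\to0$, in which the first map is $x\otimes1-1\otimes x$. As in \eqref{eq:restrict},
\[\Ext^j_{\KK_0}(\KK_0\otimes F',\KK_0\otimes F)=\Ext^j(L',\KK_0\otimes F)=\KK_0\otimes\Ext^j(F',F).\]
On this space $x\otimes1-1\otimes x$ is injective, and its cokernel is $\Ext^j(F',F)$ with the right action. Hence $\Ext^{1+i}_{\KK_0}(F',\KK_0\otimes F)\cong\Ext^i(F',F)$.
\end{proof}

\begin{proposition}\label{prop:conic}
Let $F\subset\DD$ be a generic fibre. Then $\KK=\End(F)\subset D$ is the function field of a curve. With dimensions and classes taken over $\KK$, the following hold.
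\begin{enumerate}
\item $\Hom(F,F\omega)=\Ext^1(F,F)=0$, and $\Ext^1(F,F\omega)$ is one-dimensional on each side.
\item $\chi(L,F)=1$ and $[F\omega]=[F]-2\pt$.
\item If $F'\subset\DD$ is $\KK$-stable and commensurable with $F$, then $\End(F')=\KK$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:restrict}, $\KK$ is a domain of finite dimension over $\KK_0$. So it is a division ring, and hence a field.

Work over $\KK_0$ for the moment, and put $k=-K\cdot[F]>0$. If $\Hom(F,F\omega)\neq0$, then composing twists of this map gives a nonzero map $L\to F\omega^n$ for every $n$. The $\KK_0$-subobject generated by its image has class $[F]-c\pt$ with $c\geq nk$. By Lemma~\ref{lem:pencil}(2), $L$ has a quotient of that class. For large $n$ this contradicts Lemma~\ref{lem:bounds}(2). So $\Hom(F,F\omega)=0$, and the rest of (1) follows from Lemma~\ref{lem:duality}.

By (1) and \eqref{eq:restrict}, $\chi(L,F)=[\KK:\KK_0]$ and $\chi(L,F\omega)=-[\KK:\KK_0]$. Thus $k=2[\KK:\KK_0]$, which gives (2). Since $k$ is the same for $F$ and $F'$, it also gives (3).
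\end{proof}

We end with two ways of recognising $D$. In both, $F\subset\DD$ is a generic fibre and $\KK=\End(F)$.

\begin{lemma}\label{lem:generate}
Let $F\subseteq F_n\subset\DD$ be $\KK$-stable subobjects in which $F$ has colength $c_n$. Let $U_n\subset D$ be left $\KK$-subspaces with $U_nF\subseteq F_n$. Suppose that $\dim_\KK U_n>c_n$ and that $\dim_\KK U_n\to\infty$. Then every element of $D$ has the form $u^{-1}u'$, with $u,u'$ in some $U_n$.
\end{lemma}

\begin{proof}
Since $F\subseteq F_n$, we have $\Hom(F_n,F\omega)=0$. By Lemma~\ref{lem:duality}, $\Ext^1(L,F_n)=0$, and so $\hom(L,F_n)=1+c_n$.

Given $0\neq y\in D$, put $L^-=L\cap y^{-1}L$ and $G=L/L^-$. By Lemma~\ref{lem:orth}(2), $\ext^1(G,F_n)=G\cdot[F]$. Hence $\hom(L^-,F_n)\leq1+c_n+G\cdot[F]$. The space $\Hom(L^-,F_n)$ contains both $U_n$ and $U_ny$, so these meet nontrivially for large $n$.
\end{proof}

\begin{lemma}\label{lem:commute}
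No element $y\in D\smallsetminus\KK$ commutes with $\KK$ and has $yF$ commensurable with $F$.
\end{lemma}

\begin{proof}
If such a $y$ is algebraic over $\KK$, then $\KK(y)F$ is commensurable with $F$. This contradicts Proposition~\ref{prop:conic}(3).

So suppose that $y$ is transcendental. Let $Q=(F+yF)/F$, with $[Q]=c\pt$. For $n\gg0$ and an embedding $O_n\subset\DD$, put $U=\Hom(O_n,F)\subset D$. Then $(U+yU)/U$ embeds in $\Hom(O_n,Q)$, and so has dimension at most $c$. Hence $\dim_\KK\sum_{i\leq m}y^iU\leq\dim_\KK U+mc$ for all $m$. It follows that $\KK(y)U$ has dimension at most $c$ over $\KK(y)$. Any finite subset of $D$ lies in some such $U$, so $\dim_{\KK(y)}D\leq c$. This has been excluded.
\end{proof}

\section{The function skewfield of a conic bundle}\label{CONIC}

We can now complete the proof of Theorem~\ref{intro-3}.

\begin{theorem}\label{thm:conic}
Let $X$ be a conic bundle whose function skewfield $D$ is not finite dimensional over its centre. Then $D$ is one of the following.
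\begin{enumerate}
\item[(a)] The quotient ring of an Ore extension $\KK[z;\varphi,\delta]$, where $\KK$ is the function field of a curve and $\varphi$ is an automorphism.
\item[(b)] The fixed ring $\KK'(t;\varphi)^\iota$. Here $\KK'$ is the function field of a curve, $\varphi$ is an automorphism of $\KK'$ of infinite order, and $\iota$ is an involution of $\KK'$ with $\iota\varphi\iota=\varphi^{-1}$, extended by $\iota(t)=t^{-1}$.
\end{enumerate}
In particular, $D$ lies on Artin's list.
\end{theorem}

\begin{proof}
Fix a generic fibre $F\subset\DD$ and put $\KK=\End(F)$. Dimensions and classes are taken over $\KK$ unless we say otherwise.

\emph{Step 1: if $F$ has a $\KK$-stable subobject $F'$ of colength one, then (a) holds.}
By Proposition~\ref{prop:conic}, $\End(F')=\KK$ and $\Hom(F,F'\omega)=0$. Moreover $\chi(L',F)=2$ and $\chi(L,F'\omega)=-2$. By Lemma~\ref{lem:duality}, the bimodule $W=\Hom(F',F)\subset D$ has dimension two on each side. It contains $\KK$. So any $z\in W\smallsetminus\KK$ satisfies $z\lambda=\varphi(\lambda)z+\delta(\lambda)$ for $\lambda\in\KK$, where $\varphi$ is an automorphism and $\delta$ is a $\varphi$-derivation.

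Put $U_n=\sum_{i\leq n}\KK z^i$ and $F_n=U_nF'$. Multiplication by $z$ gives semilinear surjections $F_n/F_{n-1}\to F_{n+1}/F_n$. So $F'$ has colength at most $n$ in $F_n$. If $U_n=U_{n+1}$ for some $n$, then $z\in\End(F_n)=\KK$, which is false. Hence $\dim U_n=n+1$, and (a) follows by applying Lemma~\ref{lem:generate} to $F'$.

We may therefore assume that $F$ has no such subobject.

\emph{Step 2: the almost split sequence.}
By Proposition~\ref{prop:conic}(1) there is a nonsplit sequence in $\Ind X$,
\[0\too F\omega\too V\overset{\pi}{\too}F\too0.\]
The connecting map $\End(F\omega)\to\Ext^1(F,F\omega)$ is bijective, so $\Hom(V,F\omega)=\Ext^1(V,F\omega)=0$. Thus composition with $\pi$ identifies $\Lambda=\End(V)$ with $\Hom(V,F)$.

In particular $\KK$ lifts to a subfield of $\Lambda$. It acts on $F\omega$ through an isomorphism onto $\End(F\omega)$, again by Proposition~\ref{prop:conic}(1). So $V\in X_\KK$, and $[V]=2[F]-2\pt$.

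The space $\Hom(F\omega,F)$ has left dimension $\chi(L\omega,F)=3$, because $\Ext^1(F\omega,F)=0$ by Lemma~\ref{lem:duality}. The sequence
\[0\too\KK\too\Hom(V,F)\too\Hom(F\omega,F)\too\Ext^1(F,F)=0\]
shows that $\Lambda$ has left dimension four. Hence $\Lambda$ is artinian. As $V$ embeds in $\DD^2$ as an essential subobject, $\Lambda\subseteq M_2(D)$.

\emph{Step 3: $\Lambda$ is semisimple.}
Suppose that its radical $J$ is nonzero. Then $J^2=0$. The common kernel $I\subset V$ of the elements of $J$ is $\KK$-stable, and both $I$ and $G=V/I$ embed in $\DD$. Any nonzero element of $J$ gives an embedding $G\to I$.

We cannot have $I=F\omega$, since $\Hom(F,F\omega)=0$. So $\pi$ embeds $I$ in $F$. Let $c$ be its colength, which is an integer. We have $c\neq0$ since the sequence does not split, and $c\neq1$ by our assumption. Now $F\omega$ has colength $c$ in $G$, so $\chi(L,G)=c-1>0$. By \eqref{eq:restrict} there is a nonzero map $F\to G$. The composite $F\to G\to I\to F$ is then a nonzero endomorphism that is not onto. This is a contradiction.

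\emph{Step 4: $\Lambda$ is not commutative.}
Otherwise every map $V\to F$, and hence every map $F\omega\to F$, would be $\KK$-linear. Take two of the latter, $z_0$ and $z_1$, that are independent over $\KK$. Then $y=z_1z_0^{-1}$ contradicts Lemma~\ref{lem:commute}.

\emph{Step 5: a bimodule of rank two.}
By Tsen's theorem, the simple factors of $\Lambda$ are matrix rings over function fields of curves. As $\Lambda\subseteq M_2(D)$ is noncommutative, $\Lambda=M_2(\KK_1)$ for such a field $\KK_1$. So $V\cong F_1\oplus F_1$, where $F_1\subset\DD$ and $\End(F_1)=\KK_1$. The $(\KK,\KK_1)$-bimodule $W=\Hom(F_1,F)\cong\Hom(F_1,V)$ has dimension two on each side. Moreover $V=W\otimes_{\KK_1}F_1$, and $\pi$ is the evaluation map.

Suppose that $W$ has a proper nonzero sub-bimodule. Then it and its quotient have dimension one on each side. So $V$ has a $\KK$-stable filtration with two factors, each of class $[F_1]_{\KK_1}$. This class must be $[F]-\pt$. The bottom factor embeds in $F$ with colength one, contrary to our assumption.

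Hence $W$ is a simple $\KK\otimes\KK_1$-module. We identify it with a field $\KK'$ that is generated by $\KK$ and $\KK_1$ and is quadratic over each of them. Let $\iota$ and $\iota_1$ be the involutions of $\KK'$ fixing $\KK$ and $\KK_1$ respectively. They are distinct.

The map $\pi$ is adjoint to a $\KK'$-linear map
\[\tau:\ V=\KK'\otimes_{\KK_1}F_1\too\Hom_\KK(\KK',F)\cong\KK'\otimes_\KK F=F^\sharp.\]
We claim that $\tau$ is injective. If not, then its image embeds in $\DD$. As $\pi$ is onto and factors through this image, the image is isomorphic to $F$. But then $\KK'\subseteq\End(F)$, which is false. So we may regard $V$ as a subobject of $F^\sharp$. Over $\KK'$ these objects have classes $[F]-\pt$ and $[F]$, so the colength is one.

\emph{Step 6: the dihedral group.}
The objects $V$ and $F^\sharp$ have the same injective hull, isomorphic to $\DD^2$. On this hull $\KK'$ acts, and so do two semilinear involutions. One is $\iota$, which preserves $F^\sharp$. The other is $\iota_1$, which preserves $V$.

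Put $t=\iota_1\iota$, and let $\varphi$ be the automorphism it induces on $\KK'$. Then $\iota t\iota=t^{-1}$. Let $\Gamma$ be the skew group ring of the infinite dihedral group $\langle\iota,\iota_1\rangle$ over $\KK'$. We have constructed a homomorphism $\Gamma\to\End(\DD^2)$. The idempotent $e=(1+\iota)/2$ projects $F^\sharp$ onto $F$, so we obtain a homomorphism
\[\theta:\ T=e\Gamma e\cong\KK'[t^{\pm1};\varphi]^\iota\too D.\]
Let $T_n$ consist of the invariants in $\bigoplus_{|i|\leq n}\KK't^i$. Then $\dim_\KK T_n=2n+1$.

Both $F^\sharp$ and $tF^\sharp=\iota_1F^\sharp$ contain $V$ with colength one. Therefore $F^\sharp$ has colength at most $2n$ in $\sum_{|i|\leq n}t^iF^\sharp$. This sum is stable under $\iota$. Its invariant part $F_n$ contains $F$ with colength at most $2n$, and $\theta(T_n)F\subseteq F_n$.

We claim that $\theta$ is injective. A nonzero element of $T_m$ generates a left ideal that meets $T_{n+m}$ in dimension at least $2n+1$, so this ideal has finite codimension. Thus if $\theta$ is not injective, then $\theta(T)$ is finite dimensional over $\KK$. It then preserves an object commensurable with $F$, and so equals $\KK$ by Proposition~\ref{prop:conic}(3).

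Choose $\lambda\in\KK$ with $\iota_1(\lambda)\neq\lambda$. For $\mu\in\KK'$, the commutator of $\lambda$ with $e\mu\iota_1e$ is $e\mu(\lambda-\iota_1(\lambda))\iota_1e$. So $e\KK'\iota_1e$ acts as zero. Since $1\in\KK'e\KK'$, it follows that $\iota_1e$ acts as zero, which is absurd. This proves the claim.

By Lemma~\ref{lem:generate}, $D$ is the quotient ring of $T$, which is $\KK'(t;\varphi)^\iota$. If $\varphi$ had finite order, this would be finite dimensional over its centre. Hence (b) holds.

\emph{Step 7: Artin's list.}
It remains to recall why the rings in (b) are on the list. As $\varphi$ has infinite order, $\KK'$ has genus at most one.

In genus one, $\varphi$ is a translation and $\iota$ is a reflection. The fixed ring is then the function skewfield of a Sklyanin algebra; this is a theorem of Van den Bergh (see \cite{VdB1} and \cite{SV}).

In genus zero we can write $\KK'=\kk(x)$ in one of two ways. The first has $\varphi(x)=qx$ and $\iota(x)=x^{-1}$. Then the fixed ring is isomorphic to $\kk(x)(t;\varphi)$, by \cite[\S13.6]{SV}. The second has $\varphi(x)=x+1$ and $\iota(x)=-x$. Then $x$ acts on $\kk(t)$ as $-t\,d/dt$, and the fixed ring is the quotient ring of the ring of differential operators on $\kk(t+t^{-1})$.
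\end{proof}

\begin{corollary}\label{cor:negative}
Let $X$ be a smooth projective surface with $K\cdot h<0$. Then either its function skewfield lies on Artin's list, or $X$ can be blown down to $\rqgr B$ for an algebra $B$ as in Theorem~\ref{thm:delpezzo}. This applies to $X=\rqgr A$ whenever $A$ is standard and the coefficient of $n$ in its Hilbert polynomial is positive.
\end{corollary}

\begin{proof}
In Theorem~\ref{thm:blowdown} we have $K'\cdot h'=K\cdot h+(K\cdot E)(h\cdot E)<K\cdot h$. So the inequality $K\cdot h<0$ persists under blowing down. By \eqref{eq:RR} and \eqref{eq:ext2}, a positive multiple of $h$ is the class of a torsion object. Hence $K$ is never nef. Now apply Theorems~\ref{thm:mmp}, \ref{thm:delpezzo} and \ref{thm:conic}.

For standard $A$, Theorem~\ref{thm:hodge} shows that $\rqgr A$ is a smooth projective surface. By \eqref{eq:RR}, the coefficient of $n$ in the Hilbert polynomial of $A$ is $-K\cdot h/2$.
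\end{proof}

\end{document}
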